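\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\A}{\mathbf{A}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\RZ}{\mathfrak{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
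\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\SH}{\mathbf{SH}}
\DeclareMathOperator{\DM}{\mathbf{DM}}

\newtheorem{Th}{Theorem}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{Rk}{Remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{claim}[lemma]{Claim}
\numberwithin{equation}{subsection}

\begin{document}

\title[Patching local uniformizations]{Patching local uniformizations, and alterations of degree prime to the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve a form of Zariski's patching problem in every dimension. If embedded local uniformization holds for the function field of a projective variety $X$ over an algebraically closed field, then a modification of $X$ maps to $X$ through a smooth projective variety, and $X$ has a smooth projective alteration of degree prime to the characteristic. Consequently, local uniformization implies that motives with integral coefficients are generated by smooth projective varieties and have duals.
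\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

In \cite{KM}, Kahn and Miyazaki extend Nisnevich squares of modulus pairs over suitable compactifications. These compactifications come from blow-ups and platification, and nothing is known about their singularities. The same difficulty runs through the theory of motives, with modulus \cite{KMSY} or without \cite{Voe}: in order to compute, one must replace a singular proper variety by a smooth one. In characteristic $p>0$, one either assumes resolution of singularities (see \cite{Koi} for modulus pairs), or inverts $p$ as in \cite{Kel}, because Gabber's alterations of degree prime to $\ell$ \cite[Exp.~X]{ILO} require $\ell\ne p$. Inverting $p$ kills the additive group and the Witt vectors, which are the first objects a modulus is meant to detect.

Zariski divided resolution of singularities into two problems: to uniformize each valuation \cite{Zar40}, and to patch the local solutions. He solved the second one in dimension $3$ \cite{Zar44}; see \cite{CP,Pil} for the present form of his argument. In higher dimension it has remained open \cite[\S 1.2]{Tem}.

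The purpose of this paper is to carry out the patching in every dimension, in a form which gives the case $\ell=p$ of Gabber's smooth alterations. Throughout, $k$ is an algebraically closed field and a \emph{variety} is an integral separated $k$-scheme of finite type. Valuations are trivial on $k$ and written additively.

We call a valuation $v$ \emph{uniformizable} if, for every finitely generated $k$-subalgebra $A$ of its ring $\sO_v$ and every nonzero $f\in A$, the inclusion factors as
\[A\to B\to \sO_v,\]
where $B$ is a smooth $k$-algebra and, at the centre of $v$ on $\Spec B$, the function $f$ is a unit times a monomial in a regular system of parameters. The usual embedded local uniformization is stronger, since it also asks that $B$ be a subring of $\sO_v$ with the same field of fractions.

\begin{Th}\label{T1}
Let $X$ be a projective variety such that every valuation of $k(X)$ is uniformizable.
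\begin{enumerate}
\item There exist a projective variety $T$, a smooth projective variety $Y$ and morphisms $T\to Y\to X$ whose composite is birational.
\item For every $N>1$, there exists an alteration $X'\to X$ of degree congruent to $1$ modulo $N$, with $X'$ smooth and projective.
\end{enumerate}
\end{Th}

In the language of \cite{KM}, a proper modulus pair with ambient space $X$ then receives a minimal morphism of degree prime to $p$ from a pair with smooth projective ambient space.

The proof has three steps. First, we glue the local uniformizations into a single smooth variety $S\to X$, of large dimension and not proper, which contains a modification of $X$ (Theorem \ref{patch}). Next we make $S$ projective, by the following result, which needs no hypothesis on valuations.

\begin{Th}\label{T2}
Let $S\to X$ be a morphism from a smooth quasi-projective variety to a projective variety, and let $T\subset S$ be a projective subvariety. Then $T\to X$ factors through a smooth projective variety.
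\end{Th}

Finally, we smooth the cycle $[T]$ modulo $N$ (Theorem \ref{smoothing}).

Here is the consequence for motives. No prime is inverted.

\begin{Th}\label{T3}
Suppose that all valuations of function fields of dimension $\le d$ over $k$ are uniformizable. Then $\Sigma^\infty_+U$ is strongly dualizable in $\SH(k)$ for every smooth variety $U$ of dimension $\le d$. If the hypothesis holds for all $d$, then the category of compact objects of $\SH(k)$ and the category $\DM_{\mathrm{gm}}(k,\Z)$ are rigid, and are generated as thick subcategories by Tate twists of smooth projective varieties.
\end{Th}

This was known under resolution of singularities \cite{Voe,Rio}. Our proof also reduces to local uniformization, for $k$ algebraically closed, the conjecture of Annala--Satriano--Sundbo that all $k$-schemes of finite type are ``resolute'' \cite[\S 3.3]{ASS}. That conjecture makes Hodge numbers additive invariants of varieties in characteristic $p$.

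\begin{Rk}
We do not prove local uniformization. The alteration in Theorem \ref{T1} is not claimed to be birational, nor to turn a given divisor into one with normal crossings. For unconditional results in other directions, see Temkin's inseparable local uniformization \cite{Tem} and the report of Perry and Schreieder on resolution in large characteristic \cite{PS}.
\end{Rk}

Several ideas come from earlier work. The dilatations in Section \ref{s2} are relatives of those of Elkik and Popescu \cite{Elk,Pop}, and the induction on generizations is modelled on \cite[\S 3]{CM}. Theorem \ref{T2} rests on de Jong's method \cite{dJ96,dJ97}. Section \ref{s4} combines Tevelev's compactifications \cite{Tev}, expansions in the style of MacLane \cite{Mac}, and residual intersections as used by Hironaka to smooth cycles \cite{Hir}.

Section \ref{s1} sets up notation and states the patching theorem, which is proved in Section \ref{s2}. Section \ref{s3} proves Theorem \ref{T2}, and Section \ref{s4} treats the smoothing of cycles. Theorems \ref{T1} and \ref{T3} are deduced in Section \ref{s5}. The appendix contains a Bertini theorem for de Jong's alterations.

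\section{Recollection on valuations; the patching theorem}\label{s1}

In this section and the next, $K$ is an extension of $k$ of finite transcendence degree.

\subsection{The Riemann--Zariski space}
Let $\RZ$ be the space of valuations of $K$, with the topology generated by the sets $\{v(f)\ge0\}$. It is spectral. The generizations of $v$ are its coarsenings by convex subgroups of the value group. The \emph{dimension} of a subset of $\RZ$ is the maximal length of a chain of specializations in it; it is finite, and is $-1$ for the empty set.

A subset is \emph{pro-open} if it is an intersection of quasi-compact open subsets. The set of generizations of a quasi-compact subset is the intersection of its quasi-compact open neighbourhoods, hence is pro-open. Compactness of the constructible topology gives:
\begin{itemize}
\item[(C)] if a filtered intersection of pro-open subsets lies in an open subset, then so does one of them.
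\end{itemize}

A \emph{divisor on $\RZ$} is a function of the form
\[v\mapsto v(D)=\min_i v(f_i)-\min_j v(g_j)\]
for finitely many $f_i,g_j\in K^\times$. It is \emph{effective} if it is everywhere $\ge0$. Divisors form a group which is stable under $\min$ and $\max$. The set $\{v(D)\ge0\}$ is quasi-compact and open. Every nonempty quasi-compact open subset has the form $\{v(A)=0\}$ with $A$ effective: this is clear for the generating sets, and sums and minima take care of intersections and unions.

If $X$ is a projective variety with a point $\xi\in X(K)$, every $v\in\RZ$ has a centre on $X$. The resulting map $\RZ\to X$ is continuous and quasi-compact, and its image is the closure of $\xi$. A coherent ideal which is trivial at $\xi$ defines an effective divisor on $\RZ$, by taking the least value of its germs at the centre.

\subsection{Charts}

\begin{defn}
A \emph{chart} $X=(X,U,\bT,\xi)$ consists of
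\begin{enumerate}
\item a projective variety $X$ and a smooth open subset $U$;
\item a finite family $\bT$ of effective Cartier divisors on $X$ such that, at each point of $U$, local equations of the members through that point are part of a regular system of parameters;
\item a $K$-point $\xi$ of $X-\Delta_X$, where $\Delta_X:=(X-U)\cup\bigcup_{T\in\bT}|T|$.
\end{enumerate}
A \emph{morphism of charts} is a morphism $\pi:X'\to X$ with $\pi\xi'=\xi$ and $\pi^{-1}(\Delta_X)\subset\Delta_{X'}$. We write $G(X)\subset\RZ$ for the quasi-compact open set of valuations with centre in $U$.
\end{defn}

The point $\xi$ need not be generic, and morphisms need not be dominant.

\begin{lemma}\label{local}
If $X$ is a chart and $v$ is uniformizable, there is a morphism of charts $X'\to X$ with $v\in G(X')$.
\end{lemma}

\begin{proof}
Let $\Spec R$ be an affine neighbourhood of the centre of $v$, and take $f\in R$ vanishing on $\Delta_X$ but not at $\xi$. Apply the definition to the images of $R$ and $f$ in $\sO_v$. After shrinking $U':=\Spec B$ around the centre, it is integral and $f$ is a unit times $\prod t_j^{a_j}$, where $a_j>0$ and the $dt_j$ are everywhere independent. Take a projective closure of $U'$ which maps to $X$, and blow up the closures of the $\{t_j=0\}$. The exceptional divisors give $\bT'$.
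\end{proof}

\subsection{The patching theorem}

\begin{thm}\label{patch}
Let $\Sigma\subset\RZ$ be a pro-open set of uniformizable valuations. For every chart $X$, there is a morphism of charts $X'\to X$ with $\Sigma\subset G(X')$.
\end{thm}

\section{Gluing charts}\label{s2}

\subsection{Definition and statement}\label{ss:J}
Let $X$ be a chart of dimension $n$. Let $\sM$ be the coherent sheaf of differentials with logarithmic poles along $\bT$. In terms of local equations $t_T$, it is
\[\sM=\Big(\Omega^1_X\oplus\bigoplus_{T\in\bT}\sO_Xe_T\Big)\Big/(dt_T-t_Te_T),\]
where replacing $t_T$ by $ut_T$ replaces $e_T$ by $e_T+du/u$. It is locally free of rank $n$ on $U$. Let $\fj$ be the product of $\Fitt_n(\sM)$ and the ideal of $X-U$, and let $J$ be the associated divisor on $\RZ$. Thus
\[G(X)=\{v(J)=0\}.\]
The blow-up $X^\flat$ of $\fj$ is a chart over $X$, with the same $U$ and the pullback of $\bT$.

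\begin{prop}\label{glue}
Let $X_3\to X_i\to X^\flat$ $(i=1,2)$ be a commutative square of charts, and let $E_1,E_2$ be effective divisors on $\RZ$. Let $\Sigma$ be the set of $v\in\RZ$ such that
\begin{enumerate}
\item $\max(v(E_1),v(E_2))=v(J)$;
\item for $i=1,2$, if $v(E_i)=v(J)>0$ then $v\in G(X_i)$;
\item if $v(E_1)>0$ and $v(E_2)>0$ then $v\in G(X_3)$.
\end{enumerate}
Then there is a morphism of charts $X'\to X^\flat$ with $\Sigma\subset G(X')$.
\end{prop}

Roughly, a point of $X'$ is a point of $X$ with a lift to $X_i$ modulo $E_i$ for $i=1,2,3$, where $E_3:=\min(E_1,E_2)$. We first put all the charts over a common base.

\subsection{A toric base}
Set $X_0=X$, and write $U_i,\bT_i$ for the data of $X_i$. We define families $\bS_i$ of effective Cartier divisors on $X_i$. Let $\bS_0=\bT$. For $i=1,2$, let $\bS_i$ consist of $\bT_i$ and the pullbacks of $\bT$ and of the exceptional divisor of $X^\flat$. Let $\bS_3$ consist of $\bT_3$ and the pullbacks of $\bS_1$ and $\bS_2$.

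Each $S\in\bS_i$ is supported in $\Delta_{X_i}$. Near a point of $U_i$ we therefore have
\begin{equation}\label{rel}
S=\sum a_TT,
\end{equation}
the sum being over the members of $\bT_i$ through that point. Only finitely many such relations occur. Let $\sD$ be the finite set of divisors on $\RZ$ formed by $E_1,E_2,E_3$ and the members of the $\bS_i$. It contains $J$.

\begin{lemma}\label{toric}
There are a smooth projective toric variety $Y$, a $K$-point of its torus, and effective toric divisors $D^Y$ inducing the $D\in\sD$, with the following property. If one of the relations $D=0$, $D\le D'$ or \eqref{rel} holds after applying $v\in\RZ$, then it holds among the $D^Y$ near the centre of $v$.
\end{lemma}

\begin{proof}
Choose $g\in(K^\times)^r$ such that $v(D)=\phi_D(v(g))$ for all $v$ and $D\in\sD$, where $\phi_D$ is a difference of two minima of integral linear forms. Replacing $\phi_D$ by $\max(\phi_D,0)$, we may assume $\phi_D\ge0$. Take a smooth projective fan such that, on each cone, each of these minima is attained by a single linear form, and none of the functions $\phi_D-\phi_{D'}$ and $\phi_S-\sum a_T\phi_T$ changes sign. This defines $Y$ and the $D^Y$.

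Near the centre of $v$, the difference of the two sides of a relation is a combination of the toric prime divisors through the centre, with coefficients of one sign. These prime divisors have positive value at $v$. Hence the sign of the combination is the sign of its value.
\end{proof}

For $0\le i\le3$, let $\Gamma_i$ be the blow-up of $X_i\times Y$ along the product of the ideals $(t_S,t_S^Y)$, $S\in\bS_i$, where $t_S,t^Y_S$ are local equations of $S,S^Y$. The $K$-point lifts to $\Gamma_i$, and we have a commutative square of pointed $Y$-varieties $\Gamma_3\to\Gamma_i\to\Gamma_0$ $(i=1,2)$.

Since $v(t_S)=v(t_S^Y)$, the ratio $u_S=t_S/t_S^Y$ is a unit at the centre of any $v$ on $\Gamma_i$. The local ring there is a localization of $\sO_{X_i\times Y}[u_S:S\in\bS_i]$.

\begin{lemma}\label{relsm}
If $v\in G(X_i)$, then $\Gamma_i\to Y$ is smooth at the centre of $v$.
\end{lemma}

\begin{proof}
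Let $T_1,\dots,T_a$ be the members of $\bT_i$ through the centre. Their equations $t_j$ define a smooth morphism to $\A^a$ on a neighbourhood $V$ of it. By base change,
\[\{t_j=u_jt_j^Y\}\subset V\times Y\times\Gm^a\]
is smooth over $Y\times\Gm^a$ (we work locally on $Y$). In particular it has no $t_j^Y$-torsion, so it is the open subset of the blow-up of $\prod(t_j,t_j^Y)$ where the ratios are units. The other ideals $(t_S,t_S^Y)$ are already principal near the centre, by \eqref{rel} and Lemma \ref{toric}.
\end{proof}

\subsection{A general construction}
For $i=1,2,3$, embed $\Gamma_i$ in a projective space $P_i$, and set
\[\sX=\Gamma_0\times P_1\times P_2\times P_3.\]
Using graphs, we view $\Gamma_1\times P_2\times P_3$, $\Gamma_2\times P_1\times P_3$ and $\Gamma_3$ as closed subvarieties of $\sX$. Let $I_1,I_2,I_3$ be their ideals, so that $I_1+I_2\subset I_3$. Let $\epsilon_i$ be a local equation of $E_i^Y$, and let
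\[\sX'\to\sX\quad\text{be the blow-up of}\quad\prod_{i=1}^3\big(I_i+(\epsilon_i)\big).\]
The $K$-point of $\Gamma_3$ lifts to $\sX'$, because the $\epsilon_i$ do not vanish at it.

\begin{lemma}\label{dil}
Let $v\in\Sigma$, and let $R'$ be the local ring of $\sX'$ at its centre. Then $R'$ is regular, the equations of the toric prime divisors through the centre are part of a regular system of parameters of $R'$, and $\fj R'$ is generated by a monomial in these equations.
\end{lemma}

\begin{proof}
If $v(J)=0$, all $\epsilon_i$ are units and $v\in G(X)$, so Lemma \ref{relsm} applies. By symmetry, we may now assume $v(E_1)=v(J)>0$. Then $v\in G(X_1)$. By Lemma \ref{toric}, $\epsilon_1$ is an equation of $J^Y$, and we may take $\epsilon_3=\epsilon_2$, which divides $\epsilon_1$.

Let $R$ be the local ring of $\sX$ at the centre and $\ol R=R/I_1$. By Lemma \ref{relsm}, $\ol R$ is essentially smooth over $Y$, and $\fj\ol R=\epsilon_1\ol R$ by construction of $\Gamma_1$. Let $c_1$ be the height of $I_1$.

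\begin{claim}\label{conormal}
The torsion of the $\ol R$-module $I_1/I_1^2$ is killed by $\epsilon_1$, and the quotient by the torsion is free of rank $c_1$.
\end{claim}

\begin{proof}
Call a finitely generated $\ol R$-module \emph{good} if it is the direct sum of a free module and a module killed by $\epsilon_1$. This property passes to direct summands and to quotients of the same rank.

The module $\sM\otimes\ol R$ has rank $n$. Its $n$-th Fitting ideal is a factor of $\epsilon_1\ol R$, so it is generated by a single minor $\delta$ of a presentation matrix, and $\delta$ divides $\epsilon_1$. By Cramer's rule, $\sM\otimes\ol R$ is generated by $n$ elements together with elements killed by $\delta$. Hence it is good. It surjects onto $\Omega^1_{\Gamma_0/Y}\otimes\ol R$ by $e_T\mapsto du_T/u_T$. The latter module has rank $n$, because $\Gamma_0\to Y$ is smooth at the $K$-point. Therefore $\Omega^1_{\sX/Y}\otimes\ol R$ is good. As $\ol R$ is essentially smooth over $Y$, the conormal sequence is split exact and shows that $I_1/I_1^2$ is a direct summand of rank $c_1$.
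\end{proof}

The elements of $I_i$ vanish at the $K$-point and $\epsilon_i$ does not. So $\epsilon_i$ generates $(I_i+(\epsilon_i))R'$, and $I_i/\epsilon_i$ lies in the maximal ideal of $R'$. Let $a_1,\dots,a_{c_1}\in I_1$ lift a basis of the free quotient in Claim \ref{conormal}. Any $a\in I_1$ can be written $\sum r_ja_j+a'$ with $\epsilon_1a'\in I_1^2$. Hence
\begin{equation}\label{gens}
I_1/\epsilon_1\subset\sum_jR\cdot a_j/\epsilon_1+(I_1/\epsilon_1)^2.
\end{equation}

Suppose $v(E_2)>0$. Then $v\in G(X_3)$, so $R/I_3$ is regular and $I_3=I_1+(b_1,\dots,b_{c_2})$, where $c_1+c_2$ is the height of $I_3$. The ring $R'$ is a localization of $R[I_1/\epsilon_1,I_3/\epsilon_2]$. Let $\fp\subset R'$ be the ideal generated by $I_1/\epsilon_1$ and $I_3/\epsilon_2$. It defines the strict transform of $\Gamma_3$; we have $R'/\fp=R/I_3$, and $\fp$ has height $c_1+c_2$. Since $\epsilon_2$ divides $\epsilon_1$, \eqref{gens} and Nakayama's lemma show that $\fp$ is generated by the $c_1+c_2$ elements $a_j/\epsilon_1$, $b_j/\epsilon_2$.

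If $v(E_2)=0$, then $R'$ is a localization of $R[I_1/\epsilon_1]$. In the same way, $\fp=(I_1/\epsilon_1)R'$ has height $c_1$, is generated by $c_1$ elements, and $R'/\fp=\ol R$.

In both cases, $R'/\fp$ is essentially smooth over $Y$. So it has a regular system of parameters containing the toric equations, and adding the generators of $\fp$ gives one for $R'$. Finally, $\fj R+I_1=\epsilon_1R+I_1$ and $I_1\subset\epsilon_1\fp$, whence $\fj R'=\epsilon_1R'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{glue}]
Let $\bT'$ be the family of pullbacks to $\sX'$ of the toric prime divisors. Let $U'$ be the open set where $\sX'$ is smooth, $\bT'$ satisfies Condition (2) in the definition of a chart, and $\fj$ and the members of $\bT$ are defined by monomials in the equations of $\bT'$. By Lemma \ref{dil}, and since the $u_T$ are units at all centres, $U'$ contains the centre of every $v\in\Sigma$. This includes the trivial valuation. The blow-up $X'$ of $\fj\sO_{\sX'}$ is an isomorphism over $U'$, and is the required chart over $X^\flat$.
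\end{proof}

\subsection{End of proof of Theorem \ref{patch}}
We argue by induction on the pair
\[(\dim\Sigma,\ \dim(\Sigma-G(X))),\]
ordered lexicographically. We may assume $\Sigma\not\subset G(X)$. Let $J$ and $X^\flat$ be as in \S\ref{ss:J}. By Lemma \ref{local}, $\Sigma$ is covered by finitely many sets $G(X_i)$, with $X_i$ a chart over $X^\flat$. It is thus enough to treat two such charts $X_1,X_2$, and to find a chart $X'$ over $X^\flat$ such that $G(X')$ contains
\[\Sigma_0:=\Sigma\cap(G(X_1)\cup G(X_2)).\]
We may assume that $Z:=\Sigma_0-G(X_1)$ is nonempty.

\subsubsection{A chart on the overlap}
The closure of $(\xi_1,\xi_2)$ in $X_1\times_{X^\flat}X_2$, with a small enough open subset and no divisors, is a chart $X_3$ over both $X_1$ and $X_2$.

Let $\Sigma_1$ be the set of generizations of points of $Z$ which lie in $G(X_1)$. It is a pro-open subset of $\Sigma$. Each of its points has a proper specialization in $Z$, so $\dim\Sigma_1<\dim\Sigma$. By induction, we may replace $X_3$ by a chart over it and assume $\Sigma_1\subset G(X_3)$. By (C), there is a quasi-compact open set $V$ with
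\[Z\subset V\subset G(X_2),\qquad V\cap G(X_1)\subset G(X_3).\]
Choose effective divisors $A_1,A_2$ with $G(X_1)=\{v(A_1)=0\}$ and $V=\{v(A_2)=0\}$, and set $A=A_1+A_2$. At each point of $\Sigma_0$, one of $A_1,A_2$ vanishes.

\subsubsection{Enlarging the overlap}
Consider the pro-open set
\[\Sigma_2=\{v\in\Sigma_0\mid v(J)\ge m\,v(A)\text{ for all }m\ge1\}.\]
Let $v\in\Sigma_2-G(X_3)$. Then $v(A)>0$, and $v(J)$ is not in the convex subgroup generated by $v(A)$. The corresponding coarsening $v'$ is a proper generization of $v$ with $v'(J)>0$. Hence every chain in $\Sigma_2-G(X_3)$ extends to a longer chain in $\Sigma-G(X)$, and
\[\dim(\Sigma_2-G(X_3))<\dim(\Sigma-G(X)).\]
By induction, we may replace $X_3$ again and assume $\Sigma_2\subset G(X_3)$. By (C), there is $m\ge1$ such that
\begin{equation}\label{collar}
\{v\in\Sigma_0\mid v(J)\ge m\,v(A)\}\subset G(X_3).
\end{equation}

\subsubsection{Conclusion}
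Set $E_i=\max(J-mA_i,0)$ for $i=1,2$. We check the conditions of Proposition \ref{glue} at $v\in\Sigma_0$. Condition (1) holds because one of the $v(A_i)$ is zero. If $v(E_i)=v(J)>0$, then $v(A_i)=0$, which gives (2). If both $v(E_i)$ are positive, then $v(J)>m\max_iv(A_i)=m\,v(A)$, and \eqref{collar} gives (3). Proposition \ref{glue} now provides $X'$. \qed

\section{Smooth projective factorizations}\label{s3}

\subsection{Reduction to a point}
We shall deduce Theorem \ref{T2} from the following statement.

\begin{thm}\label{point}
Let $W$ be a projective variety, and let $s\in W(k)$ be a point with a smooth punctured neighbourhood. There is a projective morphism $W'\to W$ whose fibre over $s$ is nonempty, which is \'etale along this fibre, and such that $W'$ is smooth outside this fibre.
\end{thm}

\begin{proof}[Proof of Theorem \ref{T2}, assuming Theorem \ref{point}]
The idea is to make $T$ contractible. Choose a projective closure $\ol S\subset\P^l$ of $S$ which maps to $X$, and forms $F_1,\dots,F_m$ of one degree $a$ which cut out $T$ in $\ol S$. Let $C$ be the total space of $\sO(-1)^{m(l+1)}$ over $\P^l$, with fibre coordinates $w_{ij}$. The equations
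\[F_i=\sum_{j=0}^lx_j^{a+1}w_{ij}\qquad(1\le i\le m)\]
define an affine bundle over $\ol S$ inside $C$. Let $W_1$ be its closure in the projective completion $\ol C$ of $C$. Then $W_1$ maps to $X$. It meets the zero section set-theoretically in $T$, and it is smooth along $T$.

The morphism $(1:w_{ij}x_h)$ from $\ol C$ to a projective space contracts the zero section to a point $s$, and is an isomorphism onto its image away from $s$. Let $W$ be the image of $W_1$. We have $W-\{s\}\simeq W_1-T$, so Theorem \ref{point} applies. The projective scheme $W'\times_WW_1$ is smooth: it is \'etale over $W_1$ at the points above $T$, and is isomorphic to an open subset of $W'$ elsewhere. A point of $W'$ above $s$ gives a lift of $T$ to it. We take the connected component containing this lift.
\end{proof}

The rest of the section proves Theorem \ref{point}. We move $W$ in a projective space, keeping it fixed to high order along its singularities other than $s$. These singularities then become those of a fixed modification of the projective space, which can be altered without regard to $s$.

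\subsection{Another general construction}
Let $n=\dim W$ and $Z=\Sing W-\{s\}$. This is a closed subset, which we may assume nonempty. Let $\sJ\subset\sO_W$ be the ideal equal to $\Fitt_n(\Omega^1_W)$ on $W-\{s\}$ and to $\sO_W$ on $W-Z$. Let $\wt W\to W$ be its blow-up, with exceptional divisor $D$.

Embed $W$ in a projective space, with codimension $c$. On a standard affine chart where $W$ has ideal $I$, a \emph{Jacobian datum} is a tuple $f=(f_1,\dots,f_c)$ in $I$ and a choice of $c$ coordinates. We write $A$ for the corresponding square submatrix of the Jacobian matrix $df$, and $\delta=\det A$. All $c\times c$ minors of $df$ restrict to sections of $\sJ$. Fix finitely many Jacobian data whose $\delta$ generate $\Fitt_n(\Omega^1_W)$ on each chart.

At a point of $W$ where $\delta\ne0$, we have $I=(f)$. Thus $I/((f)+I^2)$ is killed by a power of $\delta$, and we can fix $e\ge2$ such that all our data satisfy
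\begin{equation}\label{kill}
\delta^{e-1}I\subset(f)+I^2.
\end{equation}

Now compose with a Veronese embedding. On each of the above charts, this adds coordinates which are polynomials in the old ones. We add them to the chosen coordinates, and add their defining equations to $f$; this preserves $\delta$ and \eqref{kill}. Hence, with the same $e$, we may assume that $W\subset P=\P^M$ with $M\ge2n$, and that
\[\sH=\sO_{\wt W}(1)(-eD)\]
is very ample. Now $c=M-n$.

Let $\theta:\sH\to\sO_{\wt W}(1)$ be the inclusion, and let $\bE\to\wt W$ be the total space of $\sH^{M+1}$. Consider the rational map
\[\phi:\bE\dashrightarrow P,\qquad(x,v)\mapsto(x_0+\theta v_0:\dots:x_M+\theta v_M).\]
It is defined near $\bE|_D$, and agrees with the projection to $W$ on $\bE|_{eD}$.

Let $\fa_1\subset\sO_P$ be the inverse image of $\sJ$ under $\sO_P\to\sO_W$. Let $\fa_2$ be the ideal of the schematic image of $\bE|_{(e+1)D}$ under $\phi$. Both have zero set $Z$. Since $e\ge2$, the pullback of $\fa_1$ is $\sO(-D)$ near $\bE|_D$. Therefore $\fa_1^{e+1}\subset\fa_2$, and the pullback of $\fa_2$ is $\sO(-(e+1)D)$ near $\bE|_D$.

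Let $Q\to P$ be the blow-up of $\fa_1\fa_2$. Remove from $\bE$ the points outside $\bE|_D$ at which all the $x_i+\theta v_i$ vanish, or which $\phi$ sends to $Z$. What remains is an open subset $\bE^\circ\supset\bE|_D$, on which $\phi$ lifts to
\[\wt\phi:\bE^\circ\to Q.\]
Moreover,
\begin{equation}\label{small}
\dim(\bE-\bE^\circ)\le n+\dim Z+1\le M.
\end{equation}
Over $\wt W-D$, the variety $\bE^\circ$ is a $\Gm$-torsor over $(\wt W-D)\times(P-Z)$.

\subsection{A key proposition}

\begin{prop}\label{key}
The morphism $\wt\phi$ is smooth outside the fibre of $\bE^\circ$ over $s$.
\end{prop}

\begin{proof}
Over $\wt W-D-\{s\}$, which is smooth, this follows from the last observation. Let $w\in D$ be a closed point. Choose a Jacobian datum whose $\delta$ is an equation of $D$ at $w$, and replace $\wt W$ by a small neighbourhood of $w$. Trivialize $\sH$ so that $\theta=\delta^e$. In the affine chart, say $x_0=1$, the map $\phi$ reads
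\begin{equation}\label{psi}
y=x+\delta(x)^eu,\qquad u_j=\frac{v_j-x_jv_0}{1+\delta(x)^ev_0}.
\end{equation}
Near $\bE|_D$, the functions $(u,v_0)$ are fibre coordinates. So $\wt\phi$ is a smooth projection followed by a map $\psi$ from an open subset of $\wt W\times\A^M$ to $Q$. Write $u=(u',u'')$, where $u'$ corresponds to the $c$ chosen coordinates. We shall prove that
\[\Psi=(\psi,u''):\wt W\times\A^M\dashrightarrow Q\times\A^n\]
is \'etale at each closed point $z$ above $w$. Let $B'$ and $B$ be the henselian local rings at $z$ and $\Psi(z)$. We construct an inverse of $\Spec B'\to\Spec B$.

Write $\delta=\delta(y)\in B$; it is a non-zero-divisor in the maximal ideal. The invertible ideals $\fa_1B$ and $\fa_2B$ are generated by $\delta$ and $\delta^{e+1}$, since this is so after pullback to $B'$. Let $A^*$ be the adjugate of $A$, and put $h=A^*f$. The entries of $A^*df$ are $c\times c$ minors of $df$, so they lie in $\fa_1$. On $W$ we have $h=0$ and $dh=A^*df$. Taylor's formula then shows that $\phi^*h$ vanishes on the whole of $\bE|_{(e+1)D}$ over our affine chart, that is, $h$ has entries in $\fa_2$. Similarly $\delta I\subset\fa_2$. Hence, over $B$,
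\[h(y)=\delta^{e+1}\sigma,\qquad(A^*df)(y)=\delta\cdot(1_c\mid C),\qquad I(y)\subset\delta^eB\]
for a vector $\sigma$ and a matrix $C$.

Take unknowns $\rho$ and $u'$, and put $x=y-\delta^e\rho u$. Taylor's formula gives
\begin{align*}
\delta(x)&=\delta\,(1+\delta^{e-1}R_1),\\
A^*(y)f(x)&=\delta^{e+1}\big(\sigma-\rho(u'+Cu'')+\delta^{e-1}R_2\big),
\end{align*}
where $R_1,R_2$ are polynomial in $\rho,u'$ over $B$. By Hensel's lemma, the system
\begin{equation}\label{hensel}
\rho=(1+\delta^{e-1}R_1)^e,\qquad\rho(u'+Cu'')=\sigma+\delta^{e-1}R_2
\end{equation}
has a unique solution in $B$, and a unique solution in $B'$. For the solution in $B$, we have $f(x)=0$ and $y=x+\delta(x)^eu$.

We claim that $x\in W(B)$. The ideal $\mathfrak i=I(x)B$ is contained in $\delta^eB$, as $x\equiv y\pmod{\delta^e}$. By \eqref{kill},
\[\delta^{e-1}\mathfrak i\subset\mathfrak i^2\subset\delta^e\mathfrak i.\]
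So $\mathfrak i=\delta\mathfrak i$, and $\mathfrak i=0$ by Nakayama's lemma. The same congruence shows that $x$ pulls $\sJ$ back to $\delta B$. Thus $x$ lifts uniquely to the blow-up of $\sJ$, and $(x,u)$ is a $B$-point of its product with $\A^M$.

In $B'$, the coordinates $u'$ and $\rho=(\delta(x)/\delta(y))^e$ solve \eqref{hensel}. By uniqueness, the pullback of our $B$-point to $B'$ is the tautological point. Our point therefore defines a morphism $\Spec B\to\Spec B'$ which is left inverse to $\Psi$. It is also right inverse, by the equality $y=x+\delta(x)^eu$ and the uniqueness of lifts to the blow-up $Q$.
\end{proof}

\subsection{End of proof of Theorem \ref{point}}
By Theorem \ref{sard}, there is a smooth projective alteration $Q'\to Q$, with Stein factorization $Q'\to Q^\sharp\to Q$, such that $Q'\to Q^\sharp$ satisfies Condition (S) of Definition \ref{defS}. Consider the projective morphism
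\[g:\sY:=\bE^\circ\times_QQ'\longrightarrow\bE^\sharp:=\bE^\circ\times_QQ^\sharp.\]
Outside the fibres over $s$, the scheme $\sY$ is smooth and $g$ satisfies (S), by Proposition \ref{key} and Lemma \ref{basechange}. Near $s$, the description of $\bE^\circ$ as a torsor shows that $\sY\to\wt W$ is smooth, and that $\sY_s\to\bE^\sharp_s$ is a birational morphism of varieties of dimension $M+1$.

Embed $\wt W$ by $\sH$, and let $\bV$ be the projective cone over it with vertex $\P^M$. The complement of the vertex is $\bE$. By \eqref{small}, $\dim(\bV-\bE^\circ)\le M$. Extend the finite morphism $\bE^\sharp\to\bE^\circ$ to a finite morphism $\bV^\sharp\to\bV$ with $\bV^\sharp\times_\bV\bE^\circ=\bE^\sharp$. Then $\dim(\bV^\sharp-\bE^\sharp)\le M$.

Embed $\bV^\sharp$ in a projective space, take a general linear subspace $L$ of codimension $M+1$, and set $W'=g^{-1}(L)$. As $L$ misses $\bV^\sharp-\bE^\sharp$, the scheme $W'$ is projective. By Lemma \ref{bertini}, it is smooth outside its fibre over $s$. Finally, $L$ meets $\bE^\sharp_s$ in a nonempty finite reduced set, over which $\sY_s\to\bE^\sharp_s$ is an isomorphism. So $W'$ is cut out by $M+1$ equations in a smooth $\wt W$-scheme of relative dimension $M+1$, and has a nonempty finite reduced fibre over $s$. It is therefore \'etale over $\wt W$ along this fibre, and $\wt W=W$ near $s$. \qed

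\section{Smoothing cycles}\label{s4}

\subsection{Main result}

\begin{thm}\label{smoothing}
Let $T\to Y$ be a morphism of projective varieties with $Y$ smooth, let $d=\dim T$ and let $N>1$. There is a morphism $T'\to Y$ from a smooth projective variety of dimension $d$ such that $[T']$ and $[T]$ have the same direct image in $\CH_d(Y)/N$.
\end{thm}

We first replace $T$ by a local complete intersection (lci).

\subsection{Preparatory lemmas}
Let $A$ be a domain with a surjection $k[\Lambda]\to A$, where $\Lambda$ is a lattice. A \emph{monomial} of $A$ is the image of an element of $k^\times\cdot\Lambda$. A homomorphism $w:\Lambda\to\Z$ defines a decreasing filtration on $k[\Lambda]$, hence on $A$. The graded ring $\gr_wA$ is a quotient of $k[\Lambda]$, possibly zero. We say that $(A,\Lambda)$ is \emph{lci} if all the $\gr_wA$ are lci over $k$.

An element $f\in A$ is \emph{$w$-regular} if it has a lift $\tilde f\in k[\Lambda]$ whose part of lowest weight, $\ini\tilde f$, is a non-zero-divisor in $\gr_wA$. In that case
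\begin{equation}\label{gr}
\gr_w(A/f)=(\gr_wA)/(\ini\tilde f).
\end{equation}
Indeed, if $b\in A$ has an initial form, then $fb$ has initial form $\ini\tilde f\cdot\ini b$. Otherwise $b$ and $fb$ lie in every step of the filtration.

\begin{lemma}\label{trop}
Let $L/k$ be a finitely generated field and $\Phi\subset L^\times$ a finite set. There is an lci pair $(A,\Lambda)$ with field of fractions $L$ in which all elements of $\Phi$ are monomials.
\end{lemma}

\begin{proof}
We use induction on the number of generators of $L$, the case $L=k$ being trivial. So let $L$ be either $L_0(x)$ with $x$ an indeterminate, or $L_0[x]/(G)$ with $G$ monic of degree $\ge2$. Write the elements of $\Phi$ as ratios of polynomials in $L_0[x]$, of degree $<\deg G$ in the second case.

Let $\Psi$ be the smallest set of nonzero polynomials which contains these, $x$ and $G$, and has the following property: if $f,F\in\Psi$, $\deg F>0$ and
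\begin{equation}\label{exp}
f=\sum f_iF^i,\qquad\deg f_i<\deg F,
\end{equation}
then the nonzero $f_i$ are in $\Psi$. A coefficient $f_i\ne f$ has smaller degree than both $f$ and $F$, so $\Psi$ is finite, by descending induction on the degree. In the second case, $G$ is its only element of degree $\ge\deg G$.

Choose an lci pair $(A_0,\Lambda_0)$ for $L_0$ in which the elements of $\Psi$ of degree $0$ are monomials. Start with $A=A_0[x^{\pm1}]$ and $\Lambda=\Lambda_0\oplus\Z$. A nonzero polynomial whose nonzero coefficients are units is a non-zero-divisor. So \eqref{exp} for $F=x$ gives:
\begin{itemize}
\item[$(\ast)$] $(A,\Lambda)$ is lci, and each $f\in\Psi$ is $w$-regular for every $w$.
\end{itemize}

We now invert the other elements $F\ne G$ of $\Psi$ of positive degree, one at a time and in order of increasing degree. At each step, we replace $A$ by $A'=A[u^{\pm1}]/(u-F)$ and add $u$ to the lattice. Let us check that $(\ast)$ is preserved. Fix $w$, and a lift $\tilde F$ as in the definition of $w$-regularity, with lowest weight $\gamma$. Then $u-F$ is $w$-regular in $A[u^{\pm1}]$, and \eqref{gr} gives
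\[\gr_wA'=\begin{cases}
0&\text{if }w(u)<\gamma,\\
(\gr_wA)[1/\ini\tilde F]&\text{if }w(u)=\gamma,\\
\big((\gr_wA)/\ini\tilde F\big)[u^{\pm1}]&\text{if }w(u)>\gamma.
\end{cases}\]
These rings are lci. In the second case, each $f\in\Psi$ remains $w$-regular with the same lift. In the third case, we use $f=\sum f_iu^i$. The nonzero $f_i$ are already monomials of $A$, so the initial form is a nonzero polynomial in $u$ with unit coefficients.

In the transcendental case we are done. In the algebraic case we take $A/G$, which is a domain with field of fractions $L$, and is lci by $(\ast)$ and \eqref{gr}.
\end{proof}

\begin{lemma}\label{lci}
Every projective variety $T$ receives a birational morphism from an lci projective variety.
\end{lemma}

\begin{proof}
Embed $T$ in $\P^m$, and apply Lemma \ref{trop} to $k(T)$ and the ratios of the nonzero coordinates. Let $H=\Spec k[\Lambda]$ and $U=\Spec A\subset H$. The map $U\to\P^m$ is the restriction of a monomial map on $H$.

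By \cite[Th.~1.2, Prop.~2.5]{Tev}, for every sufficiently fine complete fan, with toric variety $Y_H$, the closure $\ol U\subset Y_H$ has flat multiplication map $H\times\ol U\to Y_H$. Choose the fan smooth, projective and fine enough for the monomial map to extend. Then $\ol U\to T$ is birational.

Every point of $Y_H$ is a translate of $\lim_{t\to0}w(t)$ for a cocharacter $w$. By flatness, the fibre over that point is isomorphic to the flat limit of the $w(t)^{-1}U$, which is $\Spec\gr_wA$. So $H\times\ol U$ is flat with lci fibres over a smooth variety. Hence it is lci, and so is $\ol U$.
\end{proof}

\subsection{End of proof of Theorem \ref{smoothing}}
We may assume $d\ge1$ and, by Lemma \ref{lci}, that $T$ is lci. Embed $T$ over $Y$ in $Y_1=Y\times\P^m$, with codimension $c\ge2$. This is a regular immersion. So the blow-up $B$ of $Y_1$ along $T$ is lci, and its exceptional divisor $E$ is a $\P^{c-1}$-bundle over $T$. The singular locus of $B$ lies over that of $T$, and has dimension at most $\dim\Sing T+c-1$.

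Let $H$ be ample on $Y_1$, and let $r$ be a large multiple of $N$, so that $rH-E$ is very ample. Let $T_1\subset B$ be the intersection of $c$ general members of $|rH-E|$. By Bertini's theorem, $T_1$ is an lci variety of dimension $d$, and either it is smooth or
\[\dim\Sing T_1<\dim\Sing T.\]
Modulo $N$, its class is $(-E)^c$, whose direct image in $Y_1$ is $-[T]$. After $2d$ repetitions of this construction, we reach a smooth variety with the required class. \qed

\section{Alterations and motives}\label{s5}

\subsection{Proof of Theorem \ref{T1}}
Let $K=k(X)$. Make $X$ a chart by taking its smooth locus, no divisors and its generic point. Theorem \ref{patch} gives a chart $(X_1,U_1,\bT_1,\xi_1)$ over $X$ with $G(X_1)=\RZ$. Let $T$ be the closure of $\xi_1$. Every point of $T$ is the centre of a valuation, so $T\subset U_1$. Since $k(X)\subset k(T)\subset K$, the morphism $T\to X$ is birational. Theorem \ref{T2} gives a factorization $T\to Y\to X$, which proves (1).

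Apply Theorem \ref{smoothing} to $T\to Y$, and push forward to $\CH_d(X)=\Z\cdot[X]$, where $d=\dim X$. The degree of $T'\to X$ is congruent to $1$ modulo $N$. In particular it is nonzero, which proves (2). \qed

\begin{remark}
The same proof applies if $K$ is any algebraic extension of $k(X)$ all of whose valuations are uniformizable. It gives an alteration $T\to X$ with $k(T)\subset K$ which factors through a smooth projective variety, and smooth alterations of degree congruent to $[k(T):k(X)]$ modulo $N$. To obtain a smooth alteration of degree prime to $p$, it is thus enough to uniformize the valuations of a union of finite extensions of $k(X)$ of degree prime to $p$.
\end{remark}

\subsection{Proof of Theorem \ref{T3}}
We use the six operations on $\SH$ \cite{Ayo,CD}. For $f:X\to\Spec k$ separated of finite type, put $h_c(X)=f_!\mathbf1$. Let $\mathcal S$ be the thick subcategory generated by the Tate twists of the $h_c(Y)$, for $Y$ smooth and projective. Such an $h_c(Y)$ is the strong dual of $\Sigma^\infty_+Y$ \cite{Rio}. So all objects of $\mathcal S$ are strongly dualizable, hence compact.

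We show that $h_c(X)\in\mathcal S$ for $\dim X\le d$, by induction on $\dim X$. For $Z\subset X$ closed, there is an exact triangle
\[h_c(X-Z)\to h_c(X)\to h_c(Z).\]
These triangles reduce us to the case of a projective variety $X$. Take $T\to Y\to X$ as in Theorem \ref{T1} (1). By the triangles and induction, $h_c(X)\to h_c(T)$ is an isomorphism in the Verdier quotient by $\mathcal S$. It factors through $h_c(Y)$, which is zero in that quotient. Hence $h_c(X)\in\mathcal S$.

If $U$ is smooth of dimension $n\le d$ with trivial tangent bundle, then $\Sigma^\infty_+U\simeq h_c(U)(n)[2n]$. By Mayer--Vietoris, $\Sigma^\infty_+U\in\mathcal S$ for every smooth $U$ of dimension $\le d$. This proves the first assertion.

If the hypothesis holds for all $d$, then $\mathcal S$ is the category of all compact objects, and also that of all strongly dualizable objects. It is therefore stable under duality, so it is generated by the Tate twists of the $\Sigma^\infty_+Y$ with $Y$ smooth and projective. The statement for $\DM_{\mathrm{gm}}(k,\Z)$ follows by applying the exact monoidal functor which sends $\Sigma^\infty_+U$ to the motive of $U$. \qed

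\appendix

\section{A Bertini theorem for alterations}

In characteristic $p$, the inverse image of a general linear subspace under a morphism from a smooth variety may be singular. We show that this does not happen for the Stein factorization of a suitable alteration. For a point $z$ of a $k$-scheme of finite type, $\dim z$ is the dimension of its closure.

\subsection{A substitute for Sard's theorem}

\begin{defn}\label{defS}
Let $g:Y\to Z$ be a proper morphism of $k$-schemes of finite type, with $Y$ smooth. We say that $g$ \emph{satisfies} (S) if, for every $z\in Z$ of dimension $r$, there are $h_1,\dots,h_r\in\sO_{Z,z}$ whose differentials are linearly independent in $\Omega^1_Y\otimes k(y)$ for all $y\in g^{-1}(z)$.

If $\partial\subset Y$ is a strict normal crossing divisor, Condition (S$_\partial$) is defined in the same way with $\Omega^1_Y(\log\partial)$. It implies (S).
\end{defn}

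By properness, the differentials stay independent over a neighbourhood of $z$.

\begin{lemma}\label{basechange}
Condition {\rm(S)} is stable under smooth base change $Z_1\to Z$.
\end{lemma}

\begin{proof}
Let $z_1$ lie over $z$, and let $a$ be the relative dimension at $z_1$. Add to the $h_i$ a set of $a$ functions whose differentials form a basis of $\Omega^1_{Z_1/Z}$. We get $\dim z+a\ge\dim z_1$ functions with independent differentials.
\end{proof}

\begin{lemma}\label{bertini}
Suppose that $g:Y\to Z$ satisfies {\rm(S)} and that $Z$ is locally closed in $\P^m$. Then $g^{-1}(L)$ is smooth for a general linear subspace $L$ of any given codimension $b$.
\end{lemma}

\begin{proof}
By noetherian induction, $Z$ is a finite union of irreducible locally closed subsets $C$, near each of which there are $r=\dim C$ functions with independent differentials along $g^{-1}(C)$. Fix $C$. If $r<b$, a general $L$ misses it, so assume $r\ge b$.

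For a closed point $z\in C\cap g(Y)$, let $\mathfrak B_z\subset T^*_z\P^m$ be the set of covectors whose pullback vanishes at some closed point of $g^{-1}(z)$. By properness it is a closed cone. It meets a linear subspace of dimension $r$ only in $0$, so its projectivization has dimension at most $m-r-1$. The $b$-dimensional subspaces of $T_z^*\P^m$ containing a given line have codimension $m-b$ in the Grassmannian. Hence those which meet $\mathfrak B_z$ nontrivially have codimension at least $r-b+1$.

Let $\gamma$ be the dimension of the Grassmannian of all $L$. The pairs $(z,L)$ with $z\in C\cap L$ form a variety of dimension $r+\gamma-b$. Those for which the conormal space of $L$ meets $\mathfrak B_z$ nontrivially form a constructible subset of dimension at most $\gamma-1$. A general $L$ belongs to no such pair, and then its $b$ equations have independent differentials at all points of $g^{-1}(C\cap L)$.
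\end{proof}

\subsection{The case of alterations}

\begin{thm}\label{sard}
Let $Q_1\to Q$ be an alteration of projective varieties, and let $Z\subsetneq Q_1$ be closed. There are a smooth projective alteration $Q'\to Q_1$ and a strict normal crossing divisor $\partial$ containing the inverse image of $Z$, such that the morphism $Q'\to Q^\sharp$ in the Stein factorization of $Q'\to Q$ satisfies {\rm(S$_\partial$)}.
\end{thm}

We follow de Jong's induction, using three known results.
\begin{itemize}
\item[(a)] \cite[4.11, 4.12]{dJ96} A normal projective variety $Q$ of dimension $n\ge2$ has a blow-up $\wt Q$ at finitely many closed points, with a morphism $\wt Q\to\P^{n-1}$ whose fibres have pure dimension $1$, whose smooth locus is dense in every fibre, and whose generic fibre is smooth and geometrically connected.
\item[(b)] \cite[Th.~2.4]{dJ97} Let $C\to B$ be a morphism of projective varieties whose generic fibre is a smooth geometrically connected curve, and let $Z\subsetneq C$ be closed. There are a projective alteration $B_1\to B$, a projective semistable curve $\sC\to B_1$ with disjoint sections in its smooth locus, a closed subset $Z_1\subsetneq B_1$ outside which $\sC$ is smooth, and a morphism $\sC\to C\times_BB_1$ which is an isomorphism on generic fibres, such that the inverse image of $Z$ lies in the union of the sections and the fibres over $Z_1$.
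\item[(c)] \cite[Th.~5.10]{Niz} A log smooth variety has a log blow-up which is smooth, with strict normal crossing boundary. Log blow-ups are projective, birational and log \'etale.
\end{itemize}

\begin{proof}
We use induction on $n=\dim Q$. If $n\le1$, the normalization of $Q_1$ will do. Let $n\ge2$. Replacing $Q$ by its normalization in $k(Q_1)$ does not change the Stein factorization. So we may assume that $Q$ and $Q_1$ are normal and that $Q_1\to Q$ is birational.

Take $\wt Q\to B=\P^{n-1}$ as in (a). Apply (b) to a projective modification of $\wt Q$ dominating $Q_1$, and to the inverse image of $Z$. Apply the induction hypothesis to $B_1\to B$ and $Z_1$; we get $(B',\partial_B)$ and a Stein factorization $B'\to B^\sharp\to B$. Endow $\sC'=\sC\times_{B_1}B'$ with the boundary formed by the sections and the fibres over $\partial_B$. It is log smooth over $(B',\partial_B)$. Let $(Q',\partial)\to\sC'$ be given by (c). It is also log smooth over $(B',\partial_B)$, so the pullback of logarithmic differentials from $B'$ is injective at every point.

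The scheme $Q^+=\wt Q\times_BB^\sharp$ is finite over $\wt Q$. It suffices to check (S$_\partial$) for $Q'\to Q^+$. Indeed, outside finitely many closed points, where there is nothing to check, $Q^\sharp$ is finite over an open subset of $Q^+$.

Let $z\in Q^+$ have image $b\in B^\sharp$, and let $h_1,\dots,h_r$ be the functions given at $b$ by induction, with $r=\dim b$. If $\dim z=r$, these functions suffice. Otherwise $\dim z=r+1$, and $z$ is a generic point of the fibre over $b$. By (a), $Q^+\to B^\sharp$ is smooth at $z$; choose a relative \'etale coordinate $h$ there.

Let $y\in Q'$ lie over $z$. Its image $z'$ in $\wt Q\times_BB'$ is a generic point of a fibre over $B'$. Near $z'$, the scheme $\wt Q\times_BB'$ is smooth over $B'$, hence normal. The proper morphism $\sC'\to\wt Q\times_BB'$ is birational there, and its fibre over $z'$ is finite because the fibres of $\sC'\to B'$ are curves. By Zariski's main theorem, it is an isomorphism near $z'$. Since $z'$ lies on none of the sections, $h$ defines a log \'etale morphism from a neighbourhood of $y$ to $(B',\partial_B)\times\A^1$. Therefore $dh_1,\dots,dh_r,dh$ are independent in $\Omega^1_{Q'}(\log\partial)\otimes k(y)$.
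\end{proof}

\end{document}
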